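\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nf}{\mathcal{N}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\fcr}{finite convergent rewriting system}

\begin{document}

\title[Rewriting systems and weakly modular graphs]
{Finite convergent rewriting systems for groups acting on weakly modular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group which acts geometrically on a weakly modular graph and contains a Morse element has a \fcr. In particular this holds for every acylindrically hyperbolic group that is Helly, systolic, or cocompactly cubulated. Special cases are all word hyperbolic groups and all limit groups, which answers two questions of Diekert, Duncan and Miasnikov. If $G$ is any group acting geometrically on a weakly modular graph, then $G*\Z$ has a \fcr.
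\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Automatic structures and finite convergent (or complete) rewriting systems are the two classical ways to compute normal forms in a group from a finite amount of data. Brittenham, Hermiller and Holt~\cite{bhh} placed them in one framework, by showing that a prefix-closed automatic structure with uniqueness and a \fcr\ each make a group autostackable. How the two notions are related to each other is much less clear. In 1998 Otto~\cite{osm} asked whether every automatic group has a \fcr. Diekert, Duncan and Miasnikov~\cite[Problems~2.6, 2.7]{ddm} posed the special cases of word hyperbolic groups and limit groups, and Gray and Linton~\cite{gl} list both among the main open questions in the area. In this paper we construct such systems from a metric condition shared by the standard combinatorial models of nonpositive curvature.

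\begin{definition}\label{def:wm}
A connected graph with path metric $d$ is {\em weakly modular} if the following holds for all vertices $b$ and $v\ne w$ with $d(b,v)=d(b,w)=k$. If $v$ and $w$ are adjacent, or have a common neighbor at distance $k+1$ from $b$, then they have a common neighbor at distance $k-1$ from $b$.
\end{definition}

Helly graphs are weakly modular, and so are the 1-skeleta of systolic complexes and of CAT(0) cube complexes; see~\cite{ccho}. Groups acting geometrically on graphs of these three kinds are biautomatic~\cite{helly},~\cite{js},~\cite{nr}. The Helly groups alone include word hyperbolic groups and finitely presented graphical $C(4)$--$T(4)$ groups~\cite{helly}, Garside groups and Artin groups of type FC~\cite{ho}, and finitely generated groups hyperbolic relative to Helly groups~\cite{ov}.

Our main result assumes in addition that the group has one direction of negative curvature, in the form of a Morse element. Every acylindrically hyperbolic group contains such an element~\cite{sisto}.

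\smallskip

\noindent{\bf Theorem~\ref{thm:main}.}
{\em Every group that acts geometrically on a weakly modular graph and contains a Morse element admits a \fcr.}

\smallskip

Finite convergent rewriting systems were previously known for constructible solvable groups~\cite{gs}, right-angled Artin groups~\cite{hm}, Artin groups of finite type~\cite{hmartin}, and closed geometric 3-manifold groups~\cite{hs}, among others. The closest earlier results are those of Gray and Linton~\cite{gl}. They treat finitely generated virtually free-by-cyclic groups, and through these the hyperbolic groups that are locally quasiconvex and virtually compact special, and the limit groups with no $\Z^3$ subgroup. Their arguments pass to a subgroup of finite index and then apply the theorem of Groves and Smith~\cite{gs} on finite extensions. Our proof uses no subgroups of finite index, and allows torsion.

The main difficulty is that a group $G$ acting on a graph may have many orbits of vertices. Greedy normal forms, such as those of Garside theory or the normal cube paths of~\cite{nr}, pass through all of these orbits, while the path of a word has to stay in one. Adding generators for the other orbits changes $G$ into its free product with a free group. This is the obstacle met by Pride and Wang~\cite{pw} in the open problem of whether having a \fcr\ passes to subgroups of finite index.

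Section~\ref{sec:bkgd} collects what we need about intervals and Morse geodesics in weakly modular graphs. In Section~\ref{sec:hub} we lay out a finite dictionary of local configurations, which we call the hub, along a Morse geodesic. Seen from a suitable direction, a translate of the hub looks like any prescribed configuration, and so a group element can stand in for vertices outside its orbit. In Section~\ref{sec:nf} we use this to define a set $\nf$ of normal forms over a finite generating set $A$, and we show the following.

\smallskip

\noindent{\bf Proposition~\ref{prop:local}.}
{\em The set $\nf$ is closed under taking subwords, and only finitely many words outside $\nf$ have all of their proper subwords in $\nf$.}

\smallskip

In Section~\ref{sec:term} we prove that replacing these finitely many words by their normal forms terminates, in whatever order the replacements are made.

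The hypotheses of Theorem~\ref{thm:main} are inherited by subgroups of finite index, and so we have the following.

\begin{corollary}\label{cor:ah}
Let $G$ be an acylindrically hyperbolic group that is Helly, systolic, or cocompactly cubulated. Then $G$ and all of its finite index subgroups admit {\fcr}s.
\end{corollary}

Word hyperbolic groups are Helly~\cite[Theorem~1.1]{helly}. Limit groups are hyperbolic relative to free abelian subgroups~\cite{dahmani}, and hence are Helly by~\cite{ov}. A group in either class is acylindrically hyperbolic or virtually abelian, and the second case is covered by~\cite{gs}. This answers the two questions from~\cite{ddm}.

\begin{corollary}\label{cor:hyp}
Every word hyperbolic group and every limit group admits a \fcr.
\end{corollary}

Finally, let $G$ be any group acting geometrically on a weakly modular graph $X$ with base vertex $o$, and let $\Gamma=G*\langle t\rangle$. Take the disjoint union $\Gamma\times_G X$ of copies of $X$, and join $[\gamma,o]$ to $[\gamma t,o]$ by an edge for each $\gamma\in\Gamma$. The group $\Gamma$ acts geometrically on the resulting graph. Each new edge separates this graph, so it is again weakly modular. Since $\Gamma$ is infinite cyclic or acylindrically hyperbolic, we obtain the following.

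\begin{corollary}\label{cor:stable}
If $G$ acts geometrically on a weakly modular graph, then $G*\Z$ admits a \fcr.
\end{corollary}

We do not know how to remove the Morse element from the hypotheses of Theorem~\ref{thm:main}, and we do not settle Otto's question for arbitrary automatic groups.

\section{Notation and background}\label{sec:bkgd}

From now on $X$ is a locally finite weakly modular graph, which we identify with its vertex set. The group $G$ acts {\em geometrically} on $X$; that is, by automorphisms, with finite vertex stabilizers and finitely many orbits of vertices. We assume that $G$ has a Morse element $g$, as defined in Section~\ref{sub:morse}. Virtually cyclic groups have {\fcr}s~\cite{gs}, so we also assume that $G$ is not virtually cyclic.

\subsection{Rewriting systems}\label{sub:rs}

Let $A$ be a finite set generating $G$ as a monoid, and let $R$ be a finite set of pairs $(u,v)$ of words over $A$ with $u=_Gv$. A {\em rewriting step} replaces a subword $u$ by $v$, for some $(u,v)\in R$. Then $R$ is a {\em \fcr} for $G$ if there is no infinite sequence of rewriting steps, and each element of $G$ has exactly one representative to which no step applies. These conditions imply that $\langle A\mid R\rangle$ is a monoid presentation of $G$.

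\subsection{Intervals and gates}\label{sub:gates}

We write $B(Y,r)$ for the closed $r$-neighborhood of a vertex or subset $Y$ of $X$, and put $\mu(r):=\max_{u\in X}|B(u,r)|$. This number is finite and at least $r$. The {\em interval} between $a$ and $b$ is
\[
I(a,b):=\{y\in X\mid d(a,y)+d(y,b)=d(a,b)\}.
\]
We often use the fact that if $y\in I(a,b)$ and $y'\in I(y,b)$, then $y'\in I(a,b)$ and $y\in I(a,y')$.

Call $y$ a {\em gate from $Z$ to $b$} if $y\in I(z,b)$ for every $z\in Z$. In that case every vertex of $I(y,b)$ is also a gate from $Z$ to $b$. Part (a) of the next lemma is a form of the known stability of intervals in weakly modular graphs (see~\cite{ccho},~\cite{helly}), and part (c) is a version of Cannon's argument on cone types~\cite{cannon}.

\begin{lemma}\label{lem:gates}
Let $a,a',b,u\in X$.
\begin{itemize}
\item[(a)] If $y\in I(a,b)$, then there is $y'\in I(y,b)\cap I(a',b)$ with $d(y,y')\le d(a,a')$.
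\item[(b)] If $Z$ spans a finite connected subgraph containing $u$, then there is a gate from $Z$ to $b$ within $|Z|-1$ of $u$. In particular there is a gate from $B(u,r)$ to $b$ within $\mu(r)$ of $u$.
\item[(c)] If $y$ is a gate from $B(u,1)$ to $b$ and $u\in I(a,y)$, then $u\in I(a,b)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By moving along a geodesic from $a$ to $a'$, we may assume that these vertices are adjacent. Call $d(\cdot,b)$ the height, and induct on $d(a,y)$. If $a'$ is higher than $a$, take $y'=y$. If they have the same height, they have a lower common neighbor $a''$, and $I(a'',b)\subseteq I(a',b)$. So we may assume that $a'$ is lower than $a$. If $y=a$, take $y'=a'$. Otherwise let $a_1\in I(a,y)$ be adjacent to $a$. If $a_1=a'$, take $y'=y$. If not, then $a_1$ and $a'$ have a lower common neighbor $a_2$. Induction applied to $a_1,a_2$ gives the required vertex, because $I(a_2,b)\subseteq I(a',b)$.

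(b) List $Z$ starting from $u$, so that each later vertex is adjacent to an earlier one. Start with the gate $u$ from $\{u\}$ to $b$, and apply (a) once for each new vertex.

(c) Let $u=a_0,\dots,a_m=a$ be a geodesic, and suppose that $u\in I(a_i,b)$ for some $i<m$. By (a), the interval $I(a_{i+1},b)$ meets $B(u,1)$, and so it contains $y$. Since $u\in I(a_{i+1},y)$, it also contains $u$. Now induct on $i$.
\end{proof}

\subsection{Morse geodesics}\label{sub:morse}

A subset $Y\subseteq X$ is {\em Morse} if for every $\lambda\ge1$ there is an $r$ such that all $(\lambda,\lambda)$-quasigeodesics with endpoints in $Y$ lie in $B(Y,r)$. An element $g$ is {\em Morse} if for some, and hence every, vertex $u$ the map $n\mapsto g^nu$ is a quasigeodesic with Morse image. This does not depend on the choice of geometric action.

A subsequence of the geodesics from $g^{-n}u$ to $g^nu$ converges to a bi-infinite Morse geodesic $\ell:\Z\to X$ at finite Hausdorff distance from $\langle g\rangle u$. We fix $\ell$, the base vertex $o:=\ell(0)$, and an integer $\delta$ bounding the Hausdorff distance between $\ell$ and $\langle g\rangle o$.

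We use the following case of the middle recurrence property of Morse geodesics, which was introduced by Dru\c{t}u, Mozes and Sapir~\cite{dms}.

\begin{lemma}[{\cite[Section~3]{adt}}]\label{lem:middle}
There is an integer $M$ with the following property. Let $p,q\in\ell$ with $m:=d(p,q)\ge3$. Then every edge path from $p$ to $q$ of length at most $9m$ has a vertex within $M$ of a vertex in the middle third of the segment of $\ell$ between $p$ and $q$.
\end{lemma}

Analogues of the next lemma were proved for injective spaces by Sisto and Zalloum~\cite{sz}, and for Garside groups by Calvez and Wiest~\cite{cw}.

\begin{lemma}\label{lem:contract}
There is an integer $\kappa\ge1$ with the following property. Let $J$ be $\ell$ or a segment of $\ell$, and let $\pi:X\to J$ send each vertex to a closest vertex of $J$. If $d(\pi a,\pi b)\ge\kappa$, then $I(a,b)$ meets $B(\pi a,\kappa)$, and consequently
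\begin{equation}\label{eq:contract}
d(a,b)\ge d(a,\pi a)+d(\pi a,b)-2\kappa.
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $m_0>\max\{3,6M,\mu(M+1)\}$. Put $p=\pi a$, $q=\pi b$ and $m=d(p,q)$, and let $Y$ be the segment of $J$ between $p$ and $q$. We claim that if $m\ge m_0$, then $I(a,b)$ has a vertex within $M$ of the middle third of $Y$.

By Lemma~\ref{lem:gates}(b) there is a gate $y$ from $Y$ to $b$ within $m$ of $q$. By Lemma~\ref{lem:gates}(a), the interval $I(z,b)$ meets $B(y,M+1)$ for each $z\in B(Y,M+1)$. Hence there is a gate $b'$ from $B(Y,M+1)$ to $b$ with $d(q,b')\le m+\mu(M+1)\le2m$. In the same way there is a gate $a'$ from $B(Y,M+1)$ to $a$ with $d(p,a')\le2m$.

The broken geodesic through $p,a',b',q$ has length at most $9m$, so it has a vertex $v$ within $M$ of the middle third of $Y$. If $v$ were in $I(p,a')\subseteq I(p,a)$, then $p$ would be a closest vertex of $J$ to $v$. This would give $d(v,p)\le M$ and $m/3\le2M$, which is false. Similarly $v\notin I(q,b')$. Thus $v\in I(a',b')$. Since $B(v,1)\subseteq B(Y,M+1)$, two applications of Lemma~\ref{lem:gates}(c) give first $v\in I(a',b)$ and then $v\in I(a,b)$. This proves the claim.

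Now suppose that $d(\pi a,\pi b)\ge m_0$. Choose $v\in I(a,b)\cap B(J,M)$ with $m':=d(\pi a,\pi v)$ least. If $m'\ge m_0$, then the claim applied to $a$ and $v$ gives $v'\in I(a,b)\cap B(J,M)$ with $d(\pi a,\pi v')\le 2m'/3+2M<m'$. Hence $m'<m_0$, and we can take $\kappa=M+m_0$.
\end{proof}

\begin{lemma}\label{lem:indep}
There is $h\in G$ such that $B(\ell,r)\cap B(h\ell,r)$ is finite for every $r$.
\end{lemma}

\begin{proof}
Let $h\in G$, and suppose that one of these intersections is infinite. Since the action is geometric, $g^{-m}hg^n$ takes the same value for two distinct pairs $(m,n)$. So $h$ conjugates a nontrivial power of $g$ to a power of $g$, and $h\ell$ is at finite Hausdorff distance from $\ell$.

Let $\pi$ be a closest point map to $\ell$, and let $v=ho$. We can choose $a,b\in h\ell$ on opposite sides of $v$, with $\pi a$ and $\pi b$ at least $\kappa$ from $\pi v$. By~\eqref{eq:contract},
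\[
d(a,b)=d(v,a)+d(v,b)\ge 2d(v,\pi v)+d(a,b)-4\kappa,
\]
and so $d(ho,\ell)\le2\kappa$. If this held for every $h$, then $\langle g\rangle$ would have finite index in $G$.
\end{proof}

\section{Clusters and the hub}\label{sec:hub}

A {\em cone} is a function $f:X\to\Z$ of the form $f=d(\cdot,v_f)+k$. We call the vertex $v_f$ its {\em apex} and the integer $k$ its {\em level}. Since cones are 1-Lipschitz, we have $f\ge f'$ everywhere if and only if $f(v_f)\ge f'(v_f)$. It follows from the triangle inequality that for any $Z\subseteq X$,
\begin{equation}\label{eq:cone}
f\ge f'\text{ and }f|_Z=f'|_Z\quad\Longrightarrow\quad v_f\text{ is a gate from $Z$ to }v_{f'}.
\end{equation}
Conversely, if $y$ is a gate from $Z$ to $v_{f'}$, then the cone $f=d(\cdot,y)+f'(y)$ satisfies $f\ge f'$ and $f|_Z=f'|_Z$.

A {\em target} is a nonempty finite set of cones. The group $G$ acts on targets, and we can {\em shift} a target by adding the same integer to all of its cones. For targets $S$ and $T$, write $S\succeq T$ if for each $f\in S$ there is $f'\in T$ with $f\ge f'$. This relation is transitive. Writing $\min T$ for the pointwise minimum of the cones in $T$, we have
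\begin{equation}\label{eq:above}
S\succeq T\quad\Longleftrightarrow\quad f(v_f)\ge(\min T)(v_f)\text{ for all }f\in S.
\end{equation}

Put $\rho:=2\kappa$. A {\em cluster} is a target whose cones are pairwise incomparable and whose apices lie in a ball of radius $\rho$. The apices in a cluster are distinct, and the levels differ by less than $2\rho$. Hence a cluster has at most $\mu(\rho)$ cones, and there are finitely many clusters up to shifts and the action of $G$.

Choose representatives $S_1,\dots,S_m$ of the clusters, with all levels in $[0,2\rho]$. Fix $h$ as in Lemma~\ref{lem:indep}, and put $U_{2i-1}:=S_i$ and $U_{2i}:=h^{-1}S_i$. Choose an integer $\nu$ such that the apices of all of the $U_j$ lie in $B(o,\nu-\delta)$.

Let $D>2\nu$ be an integer, to be specified below. For $1\le j\le2m$, put $p_j:=\ell(jD)$, choose $k_j$ with $d(g^{k_j}o,p_j)\le\delta$, and put $C_j:=g^{k_j}U_j$. The apices of $C_j$ lie in $B(p_j,\nu)$. The {\em hub} is the target
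\[
H:=C_1\cup\dots\cup C_{2m}.
\]
From now on $J$ is the segment of $\ell$ from $p_1$ to $p_{2m}$, and $\pi:X\to J$ is a closest point map. For $x\in G$ and $u\in X$, define the {\em deviation}
\[
\dev_{x,j}(u):=d(\pi(x^{-1}u),p_j).
\]
It is small when $u$ projects to $xJ$ close to the cluster $xC_j$. The proof of the following lemma is the usual argument for Behrstock's inequality~\cite{behrstock}.

\begin{lemma}\label{lem:hub}
There is an integer $L\ge0$, independent of $D$, with the following property. For every cluster $S$ and every $u\in X$, there are $x\in G$ and $j$ such that $S$ is a shift of $xC_j$ and $\dev_{x,j}(u)\le L$.
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded independently of $D$, $S$ and $u$. We may assume that $S=S_i$. Put $x_1=g^{-k_{2i-1}}$ and $x_2=hg^{-k_{2i}}$, so that $S=x_1C_{2i-1}=x_2C_{2i}$. We have $x_1\ell\subseteq B(\ell,2\delta)$ and $x_2\ell\subseteq B(h\ell,2\delta)$, and the vertices $o_1=x_1p_{2i-1}$ and $o_2=x_2p_{2i}$ are at bounded distance from $o$.

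For $t=1,2$ let $\pi_t=x_t\pi x_t^{-1}$ and $q_t=\pi_tu$. Assume that $d(u,q_2)\le d(u,q_1)$; the other case is symmetric. We show that $d(q_1,o_1)$ is bounded. Put $q=\pi_1q_2$.

If $d(q,q_1)\ge\kappa$, then~\eqref{eq:contract} applied to $u$ and $q_2$ gives $d(q_1,q_2)\le2\kappa$. If $d(q,q_1)<\kappa$ and $d(q,\pi_1o_2)\ge\kappa$, then by Lemma~\ref{lem:contract} the interval $I(q_2,o_2)$ meets $B(q_1,2\kappa)$, and by the Morse property this interval lies in a bounded neighborhood of $x_2\ell$. In both cases $q_1$ is at bounded distance from each of $\ell$ and $h\ell$, so $d(q_1,o)$ is bounded by the choice of $h$. In the remaining case $d(q_1,\pi_1o_2)<2\kappa$, while $d(\pi_1o_2,o_1)\le2d(o_1,o_2)$.
\end{proof}

We can now fix the remaining constants. Let
\[
E:=\nu+4\kappa+2\rho\mu(\rho),\qquad D:=4L+100(\nu+E).
\]
Choose an integer $\Lambda\ge\nu+E$ with $B(J,\nu+E)\subseteq B(o,\Lambda)$, and let
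\[
c:=3\Lambda+\mu(1),\qquad N:=100\,\mu(\mu(c)).
\]
In particular $\kappa\le\rho\le\Lambda$ and $N\ge100\mu(c)\ge100c\ge300\Lambda$.

\begin{lemma}\label{lem:proj}
Let $a,a',w\in X$.
\begin{itemize}
\item[(a)] If $d(a,a')+2\Lambda<d(a,o)$, then $d(\pi a,\pi a')<\kappa$.
\item[(b)] If $w\in B(o,\Lambda)$, $a'\in I(a,w)$ and $d(a',o)>4\Lambda$, then $d(\pi a,\pi a')<\kappa$.
\item[(c)] The interval $I(a,w)$ meets $B(\pi a,\kappa+d(w,J))$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (b) the interval $I(a,a')$ misses $B(o,2\Lambda)$, which contains $B(J,\kappa)$; in (b) this is because every vertex of $I(a,a')$ is at least $d(a',w)>3\Lambda$ from $w$. Now apply Lemma~\ref{lem:contract}. For (c), use Lemma~\ref{lem:contract} if $d(\pi a,\pi w)\ge\kappa$, and use the vertex $w$ otherwise.
\end{proof}

\begin{definition}\label{def:relay}
Let $T$ be a target and $u\in X$. The {\em view} of $T$ from $u$ is the set of minimal elements of $\{f|_{B(u,c)}\mid f\in T\}$ in the pointwise order. A {\em relay} for $T$ at $u$ is a cluster $S$ such that:
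\begin{enumerate}
\item $S\succeq T$;
\item restriction to $B(u,c)$ is a bijection from $S$ to the view of $T$ from $u$;
\item $|d(u,v_f)-N|\le\rho$ for all $f\in S$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:formal}
Let $S$ be a relay for $T$ at $u$, and let $T'$ be a target.
\begin{itemize}
\item[(a)] If $T'\succeq T$ and the apices of $T'$ lie in $B(u,c)$, then $T'\succeq S$.
\item[(b)] If $f\in S$, $f'\in T$ and $f\ge f'$, then $f=f'$ on $B(u,c)$, and $v_f$ is a gate from $B(u,c)$ to $v_{f'}$.
\item[(c)] If $S\succeq T'\succeq T$, then $S$ is a relay for $T'$ at $u$, and every relay for $T'$ at $u$ is a relay for $T$ at $u$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from~\eqref{eq:above}, since $\min S=\min T$ on $B(u,c)$. Part (b) follows from the minimality of $f|_{B(u,c)}$ and~\eqref{eq:cone}. In (c), the targets $S$ and $T$ have the same view from $u$, so $T'$ has this view as well, and both statements follow.
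\end{proof}

The next lemma says that from a distance the hub always looks like a cluster. This is where we need the radius $\rho$ to be independent of the size of the hub.

\begin{lemma}\label{lem:relay}
Let $u\in X$ with $d(u,o)\ge3N/2$.
\begin{itemize}
\item[(a)] If $d(\pi u,p_j)\le D/4$, then $H$ and $C_j$ have the same view from $u$ and the same relays at $u$.
\item[(b)] There is a relay for $H$ at $u$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $z\in B(u,c)$, $e\in C_j$, and $f\in C_i$ with $i\ne j$. Lemma~\ref{lem:proj}(a) gives $d(\pi z,p_j)\le D/4+\kappa$, and so $d(\pi z,p_i)\ge3D/4-\kappa$. Applying~\eqref{eq:contract} to $z$ and $p_i$, we find
\[
e(z)\le d(z,\pi z)+\tfrac14D+\kappa+\nu+2\rho<d(z,\pi z)+\tfrac34D-3\kappa-\nu\le f(z).
\]
Thus the views agree, and only cones of $C_j$ restrict to members of the view. By Lemma~\ref{lem:formal}(b), every relay $S$ for $H$ at $u$ satisfies $S\succeq C_j$. Conversely $S\succeq C_j$ implies $S\succeq H$.

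(b) If $d(\pi u,p_j)\le D/4$ for some $j$, let $p$ be the center of a ball of radius $\rho$ containing the apices of $C_j$. Otherwise let $p=\pi u$. In both cases $d(u,p)\ge N$. By Lemma~\ref{lem:gates}(b) there is a gate $q$ from $B(u,\mu(c))$ to $p$ within $\mu(\mu(c))$ of $u$. Moving it toward $p$, we may assume that $d(u,q)=N$.

For each member of the view of $H$ from $u$, choose one cone $f\in H$ restricting to it, and a gate $y\in B(u,\mu(c))$ from $B(u,c)$ to $v_f$. There is a vertex $w\in I(y,v_f)\cap B(p,\rho)$. Indeed, in the first case $f\in C_j$ and we take $w=v_f$. In the second case Lemma~\ref{lem:proj}(a) gives $d(\pi y,p)<\kappa$, so $d(\pi y,\pi v_f)\ge D/4-\kappa-2\nu\ge\kappa$, and Lemma~\ref{lem:contract} provides $w$.

Since $q\in I(p,y)$, Lemma~\ref{lem:gates}(a) gives $y'\in I(w,y)$ with $d(q,y')\le\rho$. Then $y'\in I(y,v_f)$, so $y'$ is a gate from $B(u,c)$ to $v_f$. The cone $d(\cdot,y')+f(y')$ is therefore at least $f$, and equals $f$ on $B(u,c)$. The cones obtained in this way are pairwise incomparable and have their apices in $B(q,\rho)$, so they form a relay.
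\end{proof}

\section{Normal forms}\label{sec:nf}

When an element $x\in G$ appears in the place of a vertex, as in $d(x,b)$ or $B(x,c)$, it stands for $xo$. Call $x,b\in G$ {\em far} if $d(x,b)\ge3N/2$. Our alphabet is the finite inverse-closed set
\[
A:=\{a\in G\setminus\{1\}\mid d(o,ao)<3N/2\}.
\]
A {\em path} is a sequence $x_0,\dots,x_n$ in $G$ with each $x_{i-1}^{-1}x_i$ in $A$. The word formed by these $n$ letters is its {\em label}.

Up to shifts, only finitely many clusters satisfy Definition~\ref{def:relay}(3) with $u=o$. Fix a total order on these shift classes. For each class, represented by $S$ say, fix a pair $(a_S,j_S)$ given by Lemma~\ref{lem:hub} with $u=o$. For $x\in G$, we order the relays $S$ for a given target at $x$ according to the classes of the clusters $x^{-1}S$. Distinct relays lie in distinct classes, because they have the same view.

Suppose that $x$ and $b$ are far. By Lemma~\ref{lem:relay}(b) there is a first relay $S=S(x,b)$ for $bH$ at $x$. Define
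\[
F(x,b):=x\,a_{x^{-1}S},\qquad j(x,b):=j_{x^{-1}S}.
\]
These depend only on $x$ and the shift class of $S(x,b)$, and $F(\gamma x,\gamma b)=\gamma F(x,b)$ for all $\gamma\in G$. Writing $x'=F(x,b)$ and $j=j(x,b)$, we have
\begin{equation}\label{eq:step}
S(x,b)\text{ is a shift of }x'C_j,\qquad \dev_{x',j}(x)\le L,\qquad |d(x,x')-N|\le2\Lambda.
\end{equation}
The last inequality holds because the apices of $x'C_j$ lie in $B(x',\Lambda)$. In particular $x^{-1}x'\in A$ and $d(x',b)\ge N/2-2\Lambda$.

\begin{lemma}\label{lem:chain}
Let $n\ge1$. Suppose that for $1\le i\le n$ the elements $x_{i-1}$ and $b$ are far and $x_i=F(x_{i-1},b)$. Put $T_i=S(x_{i-1},b)$ and $j=j(x_{n-1},b)$.
\begin{itemize}
\item[(a)] There are apices $v_i$ of $T_i$ and $v$ of $bH$ such that $x_0,v_1,\dots,v_n,v$ lie in this order on a geodesic, and each $v_i$ is a gate from $B(x_0,i)$ to $v$.
\item[(b)] Both $d(x_0,x_n)$ and $d(x_0,b)$ are at least $n(N-2\Lambda)-\Lambda$.
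\item[(c)] $\dev_{x_n,j}(x_0)\le L+2\kappa$.
\item[(d)] If $n\ge2$, then $x_0$ and $x_n$ are far and $F(x_0,x_n)=x_1$.
\end{itemize}
\end{lemma}

\begin{proof}
The apices of $T_i$ lie in $B(x_i,\Lambda)$, so Lemma~\ref{lem:formal}(a) gives
\[
T_1\succeq T_2\succeq\dots\succeq T_n\succeq bH.
\]
Choose cones $f_1\ge\dots\ge f_n\ge f$ in these targets, with apices $v_1,\dots,v_n,v$. By Lemma~\ref{lem:formal}(b) we have $f_1(x_0)=f(x_0)$. Hence all of these cones agree at $x_0$, and by~\eqref{eq:cone} their apices lie in order on a geodesic from $x_0$.

The same lemma shows that $v_i$ is a gate from $B(x_{i-1},c)$ to $v$. In particular $v_1$ is a gate from $B(x_0,1)$ to $v$. Suppose that $v_i$ is a gate from $B(x_0,i)$ to $v$, where $i<n$, and let $z\in B(x_0,i+1)$. By Lemma~\ref{lem:gates}(a), the interval $I(z,v)$ meets $B(v_i,1)\subseteq B(x_i,c)$, and so it contains $v_{i+1}$. This proves (a).

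Part (b) follows, since $d(x_0,v_1)$ and each $d(v_{i-1},v_i)$ are at least $N-2\Lambda$.

For $n=1$, part (c) is contained in~\eqref{eq:step}. For $n\ge2$, consider projections to $x_nJ$. Those of $x_{n-1}$ and $v_{n-1}$ are within $\kappa$ by Lemma~\ref{lem:proj}(a). Those of $v_{n-1}$ and $x_0$ are within $\kappa$ by Lemma~\ref{lem:proj}(b), because $v_{n-1}\in I(x_0,v_n)$. Now use~\eqref{eq:step}.

Finally let $n\ge2$. Then $x_0$ and $x_n$ are far by (b). By (c) and Lemma~\ref{lem:relay}(a), the targets $x_nH$ and $T_n$ have the same relays at $x_0$, up to a shift. By Lemma~\ref{lem:formal}(c), the first relay for $T_n$ at $x_0$ is $T_1$. This proves (d).
\end{proof}

We define the {\em normal path} from $x$ to $b$ recursively. If $x=b$, it is the path of length zero. If $x$ and $b$ are distinct but not far, it is the path $x,b$. If they are far, it is $x$ followed by the normal path from $F(x,b)$ to $b$. The recursion ends by Lemma~\ref{lem:chain}(b). The label of this path depends only on $x^{-1}b$, so the set $\nf\subseteq A^*$ of labels of normal paths contains exactly one representative of each element of $G$. It contains all words of length at most one.

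\begin{proposition}\label{prop:local}
The set $\nf$ is closed under taking subwords, and only finitely many words outside $\nf$ have all of their proper subwords in $\nf$.
\end{proposition}

\begin{proof}
Terminal subpaths of normal paths are normal by definition, and initial subpaths are normal by Lemma~\ref{lem:chain}(d). This gives the first statement.

For the second, let $x_0,\dots,x_n$ be a path with $n\ge3N+3$, such that $x_0,\dots,x_{n-1}$ and $x_1,\dots,x_n$ are normal. We show that the whole path is normal. Put $b=x_n$, $S=S(x_{n-2},b)$, $j=j(x_{n-2},b)$ and $Y=B(x_1,3N)$. We apply Lemma~\ref{lem:chain} to the sequence $x_1,\dots,x_{n-1}$.

By part (a) of that lemma, some vertex of $B(x_{n-2},\Lambda)$ is a gate from $Y$ to an apex of $bH$. Any two apices of $bH$ are within $2\Lambda$ of each other. So by Lemma~\ref{lem:gates}(a), for all $z\in Y$ and $f'\in bH$ there is a vertex $w\in I(z,v_{f'})\cap B(x_{n-2},c)$. Given $f'$, choose $f\in S$ with $f\le f'$ on $B(x_{n-2},c)$. Then
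\[
f(z)\le d(z,w)+f(w)\le d(z,w)+f'(w)=f'(z),
\]
and so $f\le f'$ on all of $Y$. We also have $S\succeq bH$ and $B(x_0,N+\rho)\subseteq Y$. It follows that $S$ and $bH$ have the same view from $x_0$ and the same minimum on $Y$. By~\eqref{eq:above}, they have the same relays at $x_0$.

By Lemma~\ref{lem:chain}(b), both $d(x_1,x_{n-1})$ and $d(x_1,b)$ exceed $10N$, so $x_0$ is far from $x_{n-1}$ and from $b$. Lemmas~\ref{lem:chain}(c) and~\ref{lem:proj}(a) give $\dev_{x_{n-1},j}(x_0)\le L+3\kappa\le D/4$. By Lemma~\ref{lem:relay}(a), the targets $S$ and $x_{n-1}H$ have the same relays at $x_0$, up to a shift. Therefore $F(x_0,b)=F(x_0,x_{n-1})=x_1$, as required.
\end{proof}

\section{Rewriting systems}\label{sec:term}

Let $R$ be the set of pairs $(u,v)$ such that $u\notin\nf$, every proper subword of $u$ is in $\nf$, and $v\in\nf$ satisfies $u=_Gv$. By Proposition~\ref{prop:local}, the set $R$ is finite and its irreducible words are exactly those in $\nf$. It remains to prove termination.

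A rewriting step can make a path longer in $X$. We therefore follow a second sequence of vertices, which stays near the path and never gets longer. Define a {\em node} to be a triple $(x,j,s)$ with $x\in G$, $1\le j\le2m$ and $s\in X$, such that
\[
d(s,v)\le E-2\rho\,|C_j|\quad\text{for some apex $v$ of $xC_j$}.
\]
We call $s$ the {\em shadow} of the node. Note that $s\in B(x,\Lambda)$, and that the bound on the right is at least $\nu+4\kappa$.

The next lemma shows that the error in the position of a shadow does not accumulate. It grows only when a cluster loses a cone, and it is reset whenever the shadow has to run along the Morse geodesic.

\begin{lemma}\label{lem:shadow}
Let $(x,i,s)$ and $(b,j,t)$ be nodes with $x$ and $b$ far. Then there is a node $(F(x,b),j(x,b),s')$ such that $s'$ is a gate from $B(s,1)$ to $t$.
\end{lemma}

\begin{proof}
After translating we may assume that $b=1$. Put $S=S(x,1)$. By Lemma~\ref{lem:gates}(b) there is a gate $y$ from $B(s,1)$ to $t$ lying in $B(s,\mu(1))\subseteq B(x,c)$. It is enough to find $f\in S$ and vertices $w,w'$ with
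\begin{equation}\label{eq:shadow}
v_f\in I(y,w),\qquad w'\in I(y,t),\qquad d(w,w')\le E-2\rho\,|S|.
\end{equation}
Indeed, Lemma~\ref{lem:gates}(a) then gives $s'\in I(y,w')\subseteq I(y,t)$ with $d(s',v_f)\le d(w,w')$.

Suppose first that $d(\pi x,p_j)\le D/4$. Then $S$ is a relay for $C_j$ at $x$, by Lemma~\ref{lem:relay}(a). For each $f\in S$ choose $f'\in C_j$ with $f\ge f'$. By Lemma~\ref{lem:formal}(b), the map $f\mapsto f'$ is injective and $v_f\in I(y,v_{f'})$. Let $e\in C_j$ satisfy $d(t,v_e)\le E-2\rho|C_j|$. If $|S|=|C_j|$, choose $f$ with $f'=e$. If $|S|<|C_j|$, choose any $f$, and recall that $d(v_{f'},v_e)\le2\rho$. In both cases~\eqref{eq:shadow} holds with $w=v_{f'}$ and $w'=t$.

Now suppose that $d(\pi x,p_j)>D/4$. We have $d(\pi y,\pi x)<\kappa$ by Lemma~\ref{lem:proj}(a), and $d(\pi t,p_j)\le2(\nu+E)$. Hence $d(\pi y,\pi t)\ge\kappa$, and Lemma~\ref{lem:contract} gives $w'\in I(y,t)\cap B(\pi x,2\kappa)$. Choose any $f\in S$ and $f'\in H$ with $f\ge f'$. Then $v_f$ lies in both $I(x,v_{f'})$ and $I(y,v_{f'})$. Since $d(v_f,o)\ge N/2-\rho>4\Lambda$, Lemma~\ref{lem:proj}(b) gives $d(\pi v_f,\pi x)<\kappa$. By Lemma~\ref{lem:proj}(c) there is $w\in I(v_f,v_{f'})\cap B(\pi x,2\kappa+\nu)$. Then $v_f\in I(y,w)$ and $d(w,w')\le\nu+4\kappa$, so~\eqref{eq:shadow} holds again.
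\end{proof}

\begin{theorem}\label{thm:main}
Every group that acts geometrically on a weakly modular graph and contains a Morse element admits a \fcr.
\end{theorem}

\begin{proof}
Suppose that there is an infinite sequence of rewriting steps for $R$. Regard the words as labels of paths starting at $1$. Each step replaces a subpath of length at least two, which we call its {\em window}, by the normal path with the same ends.

We make every term of every path into a node. For the first path this is done arbitrarily. Consider a step whose window runs from $x$ to $b$. If $x=b$, we remove all nodes of the window except the last. Otherwise we keep the two end nodes and remove the nodes between them. If $x$ and $b$ are far, we then create the interior nodes of the normal path from left to right, using Lemma~\ref{lem:shadow}. The {\em parent} of a new node is the node just before it when it is created. A new node is considered distinct from all earlier ones, even if it is given by the same triple. By construction, the shadows of the nodes on the new subpath lie in order on a geodesic. We denote a node by its first coordinate $x$ and write $s_x$ for its shadow.

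\smallskip

{\em Step 1: The windows eventually have geodesic shadows.}
Put $K=2\Lambda+1$. The {\em weight} of a path is the sum of $\max\{d(s_y,s_{y'}),K\}$ over all pairs $y,y'$ of consecutive nodes. Consider a step with window from $x$ to $b$. The window has weight at least $2K$, and at least $d(s_x,s_b)$. There are three cases.
\begin{itemize}
\item If $x$ and $b$ are far, then consecutive shadows on the new subpath are at least $N/2-4\Lambda\ge K$ apart, so this subpath has weight $d(s_x,s_b)$.
\item If $x$ and $b$ are distinct in $G$ but not far, then the new subpath has weight $\max\{d(s_x,s_b),K\}$.
\item If $x=b$ in $G$, then $d(s_x,s_b)\le2\Lambda$, and the weight of the whole path drops by at least $2K-2\Lambda$.
\end{itemize}
Thus the weight never increases, and after discarding finitely many steps we may assume that it is constant. Then the number of nodes in a path is bounded, the third case does not occur, and every window has weight exactly $d(s_x,s_b)$. So the shadows in each window lie in order on a geodesic, at least $K$ apart.

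Call a node {\em permanent} if it is never removed. There are finitely many permanent nodes, so from some time on all of them are present. They include the two ends of the path, and every window lies between two consecutive permanent nodes. One of the resulting subpaths is rewritten infinitely often, and we restrict attention to it. Thus we may assume that the first node $x_0$ and the last node $b_0$ are the only permanent nodes. In particular the second node is removed again and again, so infinitely many windows start at $x_0$.

\smallskip

{\em Step 2: All of the shadows lie in order on a geodesic.}
Put $a=s_{x_0}$. Call a node $y$ {\em tight} if the shadows of the nodes from $x_0$ to $y$ lie in order on a geodesic. The tight nodes form an initial segment of the path, which contains the second node. By Step 1, a rewriting step does not change the sum of the distances between consecutive shadows across its window. So a node is either always tight or never tight.

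Consider a step with window from $x$ to $b$, and suppose that it creates a tight node. Then $x$ and the first new node $y$ are tight, so $s_x\in I(a,s_y)$. Since $s_y$ is a gate from $B(s_x,1)$ to $s_b$, Lemma~\ref{lem:gates}(c) gives $s_x\in I(a,s_b)$. Hence $b$ is tight.

It follows that the last tight node changes only when it is removed, and that it is then succeeded by the first node of the window, whose shadow is strictly closer to $a$. This can happen only finitely often. So the last tight node is eventually permanent, and it must be $b_0$. Therefore all nodes are tight at all times.

\smallskip

{\em Step 3: Each interior node acts only through its own cluster.}
Let $(y,j,s_y)$ be a node created from now on, with parent $y^-$. Let $x$ be a node which precedes $y$ at some time and is far from $y$. By Step 2, both $s_{y^-}$ and $s_x$ lie in $I(a,s_y)$. By Lemma~\ref{lem:proj}(a) and (b), the projections to $yJ$ of consecutive terms in the list
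\[
y^-,\quad s_{y^-},\quad a,\quad s_x,\quad x
\]
are within $\kappa$ of each other. With~\eqref{eq:step} this gives $\dev_{y,j}(x)\le L+4\kappa\le D/4$. By Lemma~\ref{lem:relay}(a),
\begin{equation}\label{eq:own}
yH\text{ and }yC_j\text{ have the same relays at }x.
\end{equation}
Every interior node is eventually removed, so after discarding finitely many more steps we may assume that~\eqref{eq:own} holds for all interior nodes $y$.

We also have $d(a,s_y)\ge d(a,s_{y^-})+N-4\Lambda$. So from some time on every interior node $y$ has $d(a,s_y)\ge N-4\Lambda$. From a later time on, every interior node either has parent $x_0$, or has $d(a,s_y)\ge2N-8\Lambda$ and is far from $x_0$. A node with parent $x_0$ stays in second place until it is removed. Hence a window that starts at $x_0$ and ends at an interior node has far ends. A window from $x_0$ to $b_0$ also has far ends, since otherwise the step would leave a single letter and the sequence would stop. We may therefore assume that every step starting at $x_0$ creates a new second node.

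\smallskip

{\em Step 4: The second node can change only finitely often.}
We attach a target $T(y)$ to every node $y\ne x_0$, so that $T(y)\succeq T(y')$ whenever $y$ precedes $y'$. Put $T(b_0)=b_0H$. For an interior node $(y,j,s_y)$, the target $T(y)$ will be a shift of $yC_j$. For the nodes now present, we choose large enough shifts, working from right to left.

Suppose that a later step, with window ending at $b$, creates a node $y$ with parent $x$. We let $T(y)$ be the first relay for $T(b)$ at $x$. This is a shift of $S(x,b)$, by~\eqref{eq:own} if $b$ is interior and by definition if $b=b_0$, and so it has the required form. We have $T(y)\succeq T(b)$. If $x\ne x_0$, then $T(x)\succeq T(b)$, and the apices of $T(x)$ lie in $B(x,c)$, so $T(x)\succeq T(y)$ by Lemma~\ref{lem:formal}(a). Thus the ordering of the targets is preserved.

Let $T_1,T_2,\dots$ be the targets of the second nodes created by the successive steps starting at $x_0$. Let $b_i$ be the last node of the window in the step that replaces $T_i$ by $T_{i+1}$. Then $T_i\succeq T(b_i)\succeq b_0H$, and $T_{i+1}$ is the first relay for $T(b_i)$ at $x_0$.

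For a target $T$, let $W(T)$ be the set of integer valued 1-Lipschitz functions on $B(x_0,c)$ that lie above some member of the view of $T$ from $x_0$. The view is the set of minimal elements of $W(T)$. We have
\[
W(T_i)\subseteq W(T(b_i))=W(T_{i+1})\subseteq W(b_0H).
\]
The functions in $W(b_0H)\setminus W(T_1)$ are uniformly bounded, so there are finitely many of them. Hence for all large $i$, the targets $T_i$ and $T(b_i)$ have the same view from $x_0$. Since $T_i$ was created as a relay at $x_0$, it is then a relay for $T(b_i)$ at $x_0$. So $T_{i+1}$ either equals $T_i$ or precedes it in the order on relays at $x_0$.

If $T_{i+1}=T_i$, then the second term of the window is already $F(x_0,b_i)$. The rest of the window is a normal path, by the definition of $R$, so the whole window is normal. This is impossible for the left side of a rule. Thus the shift classes of the clusters $x_0^{-1}T_i$ eventually form an infinite strictly decreasing sequence in a finite totally ordered set, a contradiction.

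Hence $R$ is terminating, and it is a \fcr\ for $G$.
\end{proof}

\end{document}
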